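# Random reals make all automorphisms of $\mathcal P(\omega)/\mathrm{Fin}$ trivial

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every automorphism of $\mathcal P(\omega)/\mathrm{Fin}$ is trivial in the random real model. More generally, this holds after adding more than $\mathfrak d$ random reals to any model of ZFC, and after adding uncountably many random reals to a model of $\mathfrak b>\aleph_1$. It also follows outright from the hypothesis that Lebesgue measure extends to all sets of reals. In ZFC, we show that no nontrivial automorphism extends to an automorphism after a random real is added. We also show that automorphisms are determined by their values on a fixed set of size at most $\max(\mathfrak d,\mathrm{non}(\mathcal N))$.

## 1. Introduction

Hirschorn [11], answering a question of Woodin, showed that uncountably many random reals always add a destructible gap to $\mathcal P(\omega)/\mathrm{Fin}$, even over a model of $\mathrm{MA}_{\aleph_1}$. He drew the same conclusion from **RVM**, the hypothesis that Lebesgue measure extends to a countably additive measure on all sets of reals. We determine the automorphisms of $\mathcal P(\omega)/\mathrm{Fin}$ in both of these settings, and in the usual random model.

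### Previous results

An automorphism of $\mathcal P(\omega)/\mathrm{Fin}$ is *trivial* if it is induced by a bijection between cofinite subsets of $\omega$. Rudin [16] showed that CH gives nontrivial automorphisms. Shelah [17] showed that consistently there are none.

Triviality of all automorphisms follows from PFA (Shelah–Steprāns [18]), from $\mathrm{OCA}+\mathrm{MA}_{\aleph_1}$ (Veličković [23]), and from OCA alone (De Bondt–Farah–Vignati [6]). It holds in PFA(S)[S] models (Dow [7]). Iterations designed for the purpose make it consistent with $\mathfrak c>\aleph_2$ (Dow [8]) and with $\mathfrak d=\aleph_1$ (Farah–Shelah [10]). The Farah–Shelah iteration uses random forcing together with other forcings, and gives continuous liftings for all isomorphisms between quotients by Borel ideals.

The familiar models that had been analysed go the other way. There are nontrivial automorphisms in the Cohen model (Shelah–Steprāns [19]) and in larger Cohen models (Brian–Dow [5]). They also exist in the Sacks, Silver, Miller, Laver and Mathias models [20, 4].

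The case of random reals is recorded as open in the survey of Farah, Ghasemi, Vaccaro and Vignati [9]. Brian and Dow [4] ask which familiar axioms imply that all automorphisms are trivial, and in which familiar models this holds. We show that RVM is such an axiom and that the random model is such a model.

### New results

Ideals on $\omega$ are proper and contain $\mathrm{Fin}$. We write $[a]_I$ for the class of $a$ modulo $I$, and $[a]$ for $[a]_{\mathrm{Fin}}$. An isomorphism $\Phi:\mathcal P(\omega)/I\to\mathcal P(\omega)/\mathrm{Fin}$ is *trivial* if some $h:\omega\to\omega$ *induces* it, meaning that
$$\Phi[a]_I=[h^{-1}(a)]\qquad\text{for all }a\subseteq\omega .$$
A function $h$ induces an isomorphism exactly when it is injective on a cofinite set and $I=\{a: a\cap \operatorname{ran}h\text{ is finite}\}$. So for $I=\mathrm{Fin}$ this is the usual notion. Consider the following statement.

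> **(R)** For every Borel ideal $I$, every isomorphism $\mathcal P(\omega)/I\to\mathcal P(\omega)/\mathrm{Fin}$ is trivial. In particular, all automorphisms of $\mathcal P(\omega)/\mathrm{Fin}$ are trivial.

Let $\mathbb B_K$ be the measure algebra of $2^K$ with the coin-tossing measure $\mu$.

**Theorem A.** *Let $\kappa$ be an uncountable cardinal. If $\kappa>\mathfrak d$ or $\mathfrak b>\aleph_1$, then $\mathbb B_\kappa$ forces* (R).

Thus over a model of CH, adding $\kappa$ random reals makes all automorphisms trivial if and only if $\kappa\ge\aleph_2$. Over a model of $\mathrm{MA}_{\aleph_1}$, any uncountable number suffices.

**Theorem B.** RVM *implies* (R).

**Theorem C.** *Let $I$ be a Borel ideal, let $\Phi:\mathcal P(\omega)/I\to\mathcal P(\omega)/\mathrm{Fin}$ be an isomorphism, and let $\mathbb B$ be an atomless probability algebra. Then $\Phi$ is trivial if and only if some condition in $\mathbb B$ forces that $\Phi$ extends to an isomorphism between the corresponding quotients of the extension.*

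In contrast, every automorphism in a model of CH extends after $\aleph_2$ Cohen reals are added [19, 5].

By an *embedding* we mean an injective Boolean homomorphism $\Theta$ of $\mathcal P(\omega)/\mathrm{Fin}$ into itself. It *fixes* $a\subseteq\omega$ if $\Theta[a]=[a]$, and *moves* $a$ otherwise.

**Theorem D.** *Let $\theta=\max(\mathfrak d,\mathrm{non}(\mathcal N))$. There is a family of at most $\theta$ subsets of $\omega$ such that the only embedding fixing all of them is the identity. Consequently $\mathcal P(\omega)/\mathrm{Fin}$ has at most $2^\theta$ automorphisms.*

### Method

Hirschorn's gap rests on a Borel–Cantelli observation [11, Claim 3.1]: a random set with independent coordinates has infinite intersection with a given set exactly when a certain series diverges. Our main lemma, Lemma 2.2, combines tests of this kind with a percolation on a tree to detect any embedding other than the identity. No definability of the embedding is assumed.

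It follows that an automorphism has at most one extension to a random extension. The extension is therefore unchanged when the generic is translated, and Fourier analysis turns this invariance into triviality. Apart from standard facts about measure algebras, the paper is self-contained.

## 2. Testing whether an embedding is the identity

This section is in ZFC and uses no forcing. Suppose $\Theta$ is an embedding and $\Theta[x]=[y]$. If $\Theta$ fixes $a$, then $\Theta[x\cap a]=[y\cap a]$. Hence:

$$\text{if exactly one of }x\cap a,\ y\cap a\text{ is finite, then }\Theta\text{ moves }a.\tag{1}$$

**Lemma 2.1.** *There are a partition of $\omega$ into consecutive finite intervals $J_0,J_1,\dots$ and rationals $\delta_j\in(0,1)$ such that, writing*
$$q_j=\prod_{k\in J_i,\ k\le j}\delta_k\qquad(j\in J_i),$$
*we have*
$$|J_i|\to\infty,\qquad \sum_i q_{\max J_i}=\infty,\qquad \sum_j q_j\delta_j<\infty. \tag{2}$$

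*Proof.* At stage $m=1,2,\dots$, put $\eta=2^{-m}$ and $\varepsilon=\eta^{2^m-1}$. Append $1/\varepsilon$ intervals of length $m$. If $j$ is the $k$-th element of one of them, $1\le k\le m$, put $\delta_j=\eta^{2^{m-k}}$. Then
$$q_j=\eta^{2^m-2^{m-k}},\qquad q_j\delta_j=\eta\varepsilon,$$
and $q_j=\varepsilon$ when $k=m$. So stage $m$ contributes $1$ to the first series in (2) and $m2^{-m}$ to the second. ∎

Fix the intervals and numbers just constructed.

### The test sets

We define countably many subsets of $\omega$ from four successive parameters.

**First parameter: a tree.** Choose $\pi_n\in\omega$, for $n\ge1$, independently with $\Pr(\pi_n=s)=2^{-s-1}$. Declare $\min(\pi_n,n-1)$ to be the parent of $n$. This makes $\omega$ a tree whose root $0$ has height $0$. Let $\operatorname{cone}(s)$ consist of $s$ and its descendants.

**Second parameter: layers.** Given $g\in\omega^\omega$, put $l_0=1$ and $l_{j+1}=\max(g(l_j),l_j+1)$. The *layer* $T_j$ is the set of nodes of height $l_j$. Put
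$$T=\bigcup_jT_j,\qquad Q_i=\bigcup_{j\in J_i}T_j .$$

**Third parameter: marks.** Choose $\rho_s\in[0,1]$, for $s\in\omega$, independently and uniformly. Call $s\in T_j$ *marked* if $\rho_s<\delta_j$. Put
$$A=\bigcup_i\{s\in Q_i: s\text{ and all its ancestors in }Q_i\text{ are marked}\},$$
$$C=\bigcup_j\{s\in T_j:\rho_s<q_j\delta_j\}.$$

**Fourth parameter: a selector.** Choose $\sigma_i\in J_i$ independently and uniformly. Put
$$D=\bigcup\{Q_i:\sigma_i=\min J_i\},\qquad E=\bigcup_iT_{\sigma_i}.$$

Each of $\pi,\rho,\sigma$ can be generated from a sequence of fair coin tosses by a fixed Borel map. We therefore regard them as given by points $r_1,r_2,r_3\in2^\omega$, respectively. Define
$$\mathcal T(r_1,g,r_2,r_3)=\{\operatorname{cone}(s):s\in\omega\}\cup\{T,A,C,D,E\}.$$
This definition is absolute between transitive models containing the parameters.

Call a subset of $2^\omega$ *large* if it is conull. Call a subset of $\omega^\omega$ *large* if it contains $\{g:g\ge^*f\}$ for some $f$. The quantifier $\forall^*$ means "for all members of some large set".

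**Lemma 2.2 (main lemma).** *If $\Theta$ is an embedding other than the identity, then*
$$\forall^*r_1\ \forall^*g\ \forall^*r_2\ \forall^*r_3\quad \Theta\text{ moves a member of }\mathcal T(r_1,g,r_2,r_3).$$

The quantifiers are nested. Each large set may depend arbitrarily on the earlier parameters, and no joint measurability is claimed or needed.

*Proof.* Once a test set is moved, the remaining parameters are irrelevant. So after each step we may assume that $\Theta$ fixes all test sets defined so far.

Take a set $b$ moved by $\Theta$. Replacing $b$ by its complement if necessary, assume $[b]\not\le\Theta[b]$. Let $B$ represent $[b]\setminus\Theta[b]$. Then $B$ is infinite and $\Theta[B]\wedge[B]=0$.

**Step 1: a branch disjoint from its image.** For each $s$, the events $\pi_n=s$, for $n\in B$ with $n>s$, are independent and have the same positive probability. So for almost every $r_1$, every node has a child in $B$. Fix such an $r_1$.

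Choose a branch $0=s_0,s_1,s_2,\dots$, with $s_k$ of height $k$, such that $x'=\{s_k:k\ge1\}\subseteq B$. Choose $y'$ disjoint from $x'$ with $\Theta[x']=[y']$.

For every $k$ we have $x'\subseteq^*\operatorname{cone}(s_k)$. Since the cones are fixed, also $y'\subseteq^*\operatorname{cone}(s_k)$. It follows that $y'$ has only finitely many nodes of each height. It also follows that there is $f\in\omega^\omega$ such that, for every $k$, all nodes of $y'$ of height at least $f(k)$ lie in $\operatorname{cone}(s_k)$.

**Step 2: separating the layers.** Fix any $g\ge^*f$. Then $l_{j+1}\ge f(l_j)$ for all large $j$. Put $a_j=s_{l_j}$ and
$$x=x'\cap T=\{a_j:j\in\omega\}.$$
Since $T$ is fixed, $\Theta[x]=[y'\cap T]$. Remove from $y'\cap T$ its finitely many nodes in a sufficiently long initial segment of layers. We obtain a set $y$ such that $\Theta[x]=[y]$, $x\cap y=\emptyset$, each $y_j=y\cap T_j$ is finite, and

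$$\text{if }j<k,\text{ then every node of }y_k\text{ is a descendant of }a_j. \tag{3}$$

**Step 3: percolation.** Suppose first that $\sum_j|y_j|q_j\delta_j=\infty$. By (2) and the two Borel–Cantelli lemmas, for almost every $r_2$ the set $x\cap C$ is finite and $y\cap C$ is infinite. Then $C$ is moved, by (1), and we are done. So assume
$$\sum_j|y_j|q_j\delta_j<\infty. \tag{4}$$

Call $j$ *bad* if $a_j\in A$ and some node of $y_j$ is marked. The event $a_j\in A$ has probability $q_j$ and depends only on marks on $x$, which is disjoint from $y$. Therefore
$$\Pr(j\text{ is bad})\le q_j\,|y_j|\,\delta_j.$$
By (4), almost surely only finitely many $j$ are bad.

Call $i$ *full* if $x\cap Q_i\subseteq A$. These events are independent and have probabilities $q_{\max J_i}$. By (2), almost surely infinitely many $i$ are full.

Fix $r_2$ with finitely many bad $j$ and infinitely many full $i$. Suppose that $j<k$ belong to the same $J_i$ and that $A$ meets both $y_j$ and $y_k$. By (3), a node of $y_k\cap A$ is a descendant of $a_j$, so $a_j\in A$. A node of $y_j\cap A$ is marked. Thus $j$ is bad. Consequently:

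$$\text{for all but finitely many }i,\ \ y\cap A\cap Q_i\text{ lies within a single layer.} \tag{5}$$

**Step 4: many layers against one.** As $|J_i|\to\infty$, there is an infinite set $Z$ of full indices with $\sum_{i\in Z}1/|J_i|<\infty$. Put
$$u=x\cap\bigcup_{i\in Z}Q_i\subseteq x\cap A.$$
Since $A$ is fixed, $\Theta[u]\le[y\cap A]$. Each $y\cap Q_i$ is finite. So by (5) we can choose $v\subseteq y\cap A$ with $\Theta[u]=[v]$ such that every $v\cap Q_i$ is a finite subset of a single layer. Let $Z'=\{i:v\cap Q_i\ne\emptyset\}$.

*Case 1: $\sum_{i\in Z'}1/|J_i|=\infty$.* The sets $Q_i$ are put into $D$ independently with probabilities $1/|J_i|$. Hence for almost every $r_3$, the set $u\cap D$ is finite and $v\cap D$ is infinite. By (1), $D$ is moved.

*Case 2: $\sum_{i\in Z'}1/|J_i|<\infty$.* For $i\in Z'$, the probability that $E$ meets $v\cap Q_i$ is $1/|J_i|$. Hence $v\cap E$ is finite for almost every $r_3$. But $u\cap E$ is always infinite, since it contains $a_{\sigma_i}$ for every $i\in Z$. By (1), $E$ is moved. ∎

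**Corollary 2.3.** *Let $X\subseteq2^\omega$ have outer measure one and let $Y\subseteq\omega^\omega$ be dominating. If an embedding fixes every member of $\mathcal T(r_1,g,r_2,r_3)$ for all $r_1,r_2,r_3\in X$ and $g\in Y$, then it is the identity.*

*Proof.* The sets $X$ and $Y$ meet all large subsets of their respective spaces. Apply Lemma 2.2, choosing the parameters in order. ∎

**Proof of Theorem D.** Close a non-null set of size $\mathrm{non}(\mathcal N)$ under finite modifications. By the zero–one law, the resulting set $X$ has outer measure one. Take $Y$ dominating of size $\mathfrak d$. Corollary 2.3 gives the required family.

If automorphisms $\Phi,\Psi$ agree on this family, then $\Psi^{-1}\Phi$ fixes all its members, so $\Phi=\Psi$. Hence there are at most $\mathfrak c^\theta=2^\theta$ automorphisms. ∎

We also need a version for many embeddings at once. Call a regular uncountable cardinal $\lambda$ *good* if the following holds in each of the spaces $2^\omega$ and $\omega^\omega$: for every sequence $(L_\alpha)_{\alpha<\lambda}$ of large sets, some point belongs to $L_\alpha$ for $\lambda$ many $\alpha$.

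**Corollary 2.4.** *Let $\lambda$ be good, and let $\Theta_\alpha$, for $\alpha<\lambda$, be embeddings other than the identity. Then some subset of $\omega$ is moved by $\Theta_\alpha$ for $\lambda$ many $\alpha$.*

*Proof.* Apply Lemma 2.2 to each $\Theta_\alpha$. Choose $r_1,g,r_2,r_3$ successively. Each time, use goodness to retain $\lambda$ many indices $\alpha$ for which the chosen parameter lies in the relevant large set. Each remaining $\Theta_\alpha$ moves a member of the same countable family $\mathcal T(r_1,g,r_2,r_3)$. As $\lambda$ is regular and uncountable, $\lambda$ many of them move the same member. ∎

## 3. Random extensions

Let $K$ be infinite. We identify a $\mathbb B_K$-generic filter with the corresponding point $G\in2^K$, and write $\dot x^G$ for the value of a name $\dot x$. "Forced" means forced by the top element. We identify $2^\omega$ with $\mathcal P(\omega)$, and write $+$ for addition modulo $2$, that is, for symmetric difference.

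We use the following standard facts; see [12] and [1, Chapter 3].

- **(F1)** $\mathbb B_K$ is ccc. Every name for a real is forced to equal $F(G\restriction S)$ for some countable $S\subseteq K$ and some Borel function $F$ in $V$. A Borel statement about such names is forced if and only if it holds almost everywhere for the corresponding functions.
- **(F2)** If $L\subseteq K$ is in $V$, then $G$ is generic over $V$ if and only if $G\restriction L$ is generic over $V$ and $G\restriction(K\setminus L)$ is generic over $V[G\restriction L]$, for the measure algebra of that model. Accordingly, $\mathbb B_K$ factors as a two-step iteration.
- **(F3)** If $c\in2^K\cap V$, then $G+c$ is generic and $V[G+c]=V[G]$.
- **(F4)** For every name $\dot f$ for a member of $\omega^\omega$, there is $g\in V$ such that $\dot f\le^*g$ is forced.
- **(F5)** For every name $\dot N$ for a null subset of $2^\omega$, there is a null Baire set $H\subseteq2^K\times2^\omega$ in $V$ such that $\dot N\subseteq\{z:(G,z)\in H\}$ is forced.

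Borel and Baire sets are reinterpreted in extensions by their codes.

**Proposition 3.1.** *In $V[G]$, an embedding that fixes every member of $\mathcal P(\omega)\cap V$ is the identity.*

*Proof.* By (F4), $\omega^\omega\cap V$ is dominating. Given $\dot N$ and $H$ as in (F5), Fubini's theorem gives $z\in V$ for which $\{w:(w,z)\in H\}$ is null. Then $z\notin\dot N$ is forced. So $2^\omega\cap V$ has outer measure one in $V[G]$. Test sets with parameters in $V$ belong to $V$, so Corollary 2.3 applies. ∎

The measure part of the next lemma is a variant of the known fact that a random real raises $\mathrm{cov}(\mathcal N)$ to at least the ground model's $\mathfrak b$; see Pawlikowski [15], and [2].

**Lemma 3.2.** *Let $\lambda$ be regular and uncountable, with $\lambda<\mathfrak b$ or $\lambda>\mathfrak d$. Then $\mathbb B_K$ forces that $\lambda$ is good.*

*Proof.* In $V$, every $\lambda$-sequence of functions has $\lambda$ many terms with a common $\le^*$-bound. This is immediate if $\lambda<\mathfrak b$, and follows from regularity if $\lambda>\mathfrak d$. By (F4), the same property is forced. This is goodness for $\omega^\omega$.

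For $2^\omega$, assume without loss of generality that $\omega\subseteq K$. Let $\dot N_\alpha$, for $\alpha<\lambda$, be names for null sets, and choose $H_\alpha$ as in (F5). There are clopen sets $O_{\alpha,n}\subseteq2^K\times2^\omega$, of measure at most $4^{-n}$, such that every point of $H_\alpha$ lies in $O_{\alpha,n}$ for infinitely many $n$.

Choose $f_\alpha(n)$ so that whether $(w,z)\in O_{\alpha,n}$ does not depend on the coordinates $w(k)$ with $k\in\omega$ and $k\ge f_\alpha(n)$. Take a strictly increasing $g\in V$ such that $g\ge^*f_\alpha$ for $\lambda$ many $\alpha$.

Fix such an $\alpha$, and an $n$ with $g(n)\ge f_\alpha(n)$. Choose $(w,z)$ according to the product measure, and condition on the event
$$z(i)=w(g(i))\quad\text{for all }i<n,$$
which has probability $2^{-n}$. If we ignore the coordinates $w(g(i))$ for $i\ge n$, the conditional distribution of $(w,z)$ is the distribution of $(w,w\circ g)$. The set $O_{\alpha,n}$ does not depend on the ignored coordinates. Therefore
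$$\mu\{w:(w,w\circ g)\in O_{\alpha,n}\}\le2^n4^{-n}.$$
By Borel–Cantelli, $(w,w\circ g)\notin H_\alpha$ for almost every $w$. So the single real $G\circ g$ is forced to avoid $\dot N_\alpha$ for $\lambda$ many $\alpha$. ∎

## 4. Translation-invariant names

Call a $\mathbb B_K$-name $\dot\Psi$ *invariant* if, for every $c\in2^K\cap V$, it is forced that $\dot\Psi^{G+c}=\dot\Psi^G$.

The next proposition is a relative of Veličković's theorem that definable automorphisms are trivial [22]. The Fourier argument is modelled on the analysis of linearity testing in [3].

**Proposition 4.1.** *Let $K$ be infinite and let $I\in V$ be a Borel ideal. Let $\dot\Psi$ be an invariant $\mathbb B_K$-name that is forced to be an isomorphism $\mathcal P(\omega)/I\to\mathcal P(\omega)/\mathrm{Fin}$. Then some $h\in V$ is forced to induce $\dot\Psi$.*

*Proof.* **Step 1: $\dot\Psi$ and its inverse preserve the ground model.** Let $I'$ be a Borel ideal. Suppose $\dot z$ is a name for a subset of $\omega$ such that $\dot z^{G+c}+\dot z^G\in I'$ is forced for every $c\in 2^K\cap V$. We claim that there is $z_0\in V$ for which $\dot z+z_0\in I'$ is forced.

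Write $\dot z=F(G\restriction S)$ as in (F1). For every $c\in2^S$, we have $F(w+c)+F(w)\in I'$ for almost every $w$. By Fubini's theorem, there is $w_0$ such that $F(w_0+c)+F(w_0)\in I'$ for almost every $c$. Then $z_0=F(w_0)$ proves the claim.

By invariance, the claim applies to names for representatives of $\dot\Psi[a]_I$ and $\dot\Psi^{-1}[b]$ whenever $a,b\in V$. We obtain a function $\varphi:\mathcal P(\omega)\to\mathcal P(\omega)$ in $V$ such that $\dot\Psi[a]_I=[\varphi(a)]$ is forced for each $a\in V$. Moreover, $[a]_I\mapsto[\varphi(a)]$ is an isomorphism onto $\mathcal P(\omega)/\mathrm{Fin}$ in $V$.

**Step 2: a formula for $\varphi$.** Assume $\omega\subseteq K$. By (F1), there are a countable $S\subseteq K\setminus\omega$ and a Borel function $F:2^\omega\times2^S\to2^\omega$ such that
$$\dot\Psi[G\restriction\omega]_I=[F(G\restriction\omega,G\restriction S)]$$
is forced.

Let $G$ be generic, and write $\Psi=\dot\Psi^G$, $t=G\restriction\omega$ and $s=G\restriction S$. Given $a\in2^\omega\cap V$, extend it by zeros to $c\in2^K$. Apply the displayed formula to the generic $G+c$. By invariance,
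$$\Psi[t+a]_I=[F(t+a,s)].$$
Since $\Psi$ preserves symmetric differences, $\Psi[a]_I=[F(t,s)+F(t+a,s)]$. By (F1), the following holds in $V$:

$$\text{for every }a,\qquad \varphi(a)=^*F(t,s)+F(t+a,s)\quad\text{for almost every }(t,s). \tag{6}$$

**Step 3: $\varphi$ is given by parities.** Work in $V$. For finite $e\subseteq\omega$, let $\chi_e(a)=(-1)^{|a\cap e|}$. These functions form an orthonormal basis of $L^2(2^\omega)$.

Put $F_n(t,s)=-1$ if $n\in F(t,s)$, and $F_n(t,s)=1$ otherwise. Define $\varphi_n(a)\in\{-1,1\}$ from $\varphi(a)$ in the same way. Let
$$f_n(a)=\iint F_n(t,s)F_n(t+a,s)\,dt\,ds,\qquad 
w_n(e)=\int\Big(\int F_n(t,s)\chi_e(t)\,dt\Big)^2ds.$$
By Parseval's identity,
$$\sum_ew_n(e)=1,\qquad f_n(a)=\sum_ew_n(e)\chi_e(a)\quad\text{for every }a.$$
In particular, $f_n$ is continuous and $|f_n|\le1$. By (6) and bounded convergence,
$$f_n(a)-\varphi_n(a)\longrightarrow0\quad\text{for every }a. \tag{7}$$
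Thus $f_n^2\to1$ pointwise. A second application of bounded convergence gives
$$\max_e w_n(e)\ \ge\ \sum_ew_n(e)^2=\int f_n(a)^2\,da\longrightarrow1.$$
Choose $e_n$ with $w_n(e_n)\to1$. Then $|f_n(a)-\chi_{e_n}(a)|\le2(1-w_n(e_n))\to0$. Both $\varphi_n(a)$ and $\chi_{e_n}(a)$ are signs, so (7) yields
$$\varphi(a)=^*\{n:|a\cap e_n|\text{ is odd}\}\quad\text{for every }a. \tag{8}$$

**Step 4: the sets $e_n$ are singletons.** Since $\varphi(\omega)=^*\omega$, only finitely many $e_n$ are empty. Suppose that $|e_n|\ge2$ for infinitely many $n$.

Form disjoint random sets $a,b$ by independently putting each integer in $a$, in $b$, or in neither, with probability $1/3$ each. Two integers together contribute any prescribed pair of parities with probability at least $2/9$. So if $|e_n|\ge2$, then $|a\cap e_n|$ and $|b\cap e_n|$ are both odd with probability at least $2/9$.

By Fatou's lemma, with positive probability this happens for infinitely many $n$. By (8), there are then disjoint $a,b$ with $\varphi(a)\cap\varphi(b)$ infinite. This is impossible, since $\varphi$ represents a Boolean homomorphism.

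Hence there is $h\in V$ with $e_n=\{h(n)\}$ for all large $n$. By (8), $\varphi(a)=^*h^{-1}(a)$ for all $a\in V$.

**Step 5: passing to the extension.** In $V$ we have $I=\{a:h^{-1}(a)\text{ is finite}\}$. This is a $\Pi^1_1$ statement, so it holds in $V[G]$. Thus $\Psi_h[a]_I=[h^{-1}(a)]$ defines an injective homomorphism in $V[G]$.

By Steps 1 and 4, the embedding $\Psi_h\circ\Psi^{-1}$ fixes every ground model set. By Proposition 3.1 it is the identity, so $\Psi=\Psi_h$. ∎

## 5. Proofs of Theorems A, B and C

### Proof of Theorem C

If $h$ induces $\Phi$, then $h$ induces an extension of $\Phi$ in every forcing extension. Indeed, the criterion in Section 1 for $h$ to induce an isomorphism is absolute.

Conversely, suppose some condition forces that $\Phi$ extends. By Maharam's theorem [13], there is a stronger condition below which $\mathbb B$ is isomorphic to $\mathbb B_K$ for some infinite $K$. So there is a $\mathbb B_K$-name $\dot\Psi$ that is forced to be an isomorphism extending $\Phi$.

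Let $G$ be generic and $c\in2^K\cap V$. By (F3), both $\dot\Psi^G$ and $\dot\Psi^{G+c}$ are isomorphisms in $V[G]$ extending $\Phi$. Thus $\dot\Psi^{G+c}\circ(\dot\Psi^G)^{-1}$ fixes all ground model sets, and is the identity by Proposition 3.1. So $\dot\Psi$ is invariant. Proposition 4.1 gives $h\in V$ that induces $\dot\Psi$, and hence induces $\Phi$. ∎

### Proof of Theorem B

We use Solovay's generic ultrapower [21], restricted to reals. Let $\nu$ be an extension of Lebesgue measure to all subsets of $X=[0,1]$. Its measure algebra $\mathbb B$ is atomless.

Every function $u:X\to\mathcal P(\omega)$ defines a $\mathbb B$-name $\tau_u$ by
$$\|n\in\tau_u\|=[\{x:n\in u(x)\}]_\nu.$$
Every name for a subset of $\omega$ is forced to equal some $\tau_u$, as one sees by choosing representatives for its Boolean values. The quotient map $\mathcal P(X)\to\mathbb B$ preserves complements and countable unions. By induction on Borel codes, for every Borel $R\subseteq\mathcal P(\omega)^k$,
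$$\|(\tau_{u_1},\dots,\tau_{u_k})\in R\|=[\{x:(u_1(x),\dots,u_k(x))\in R\}]_\nu. \tag{9}$$

Let $I$ be a Borel ideal and $\Phi:\mathcal P(\omega)/I\to\mathcal P(\omega)/\mathrm{Fin}$ an isomorphism. Choose functions $\varphi,\psi:\mathcal P(\omega)\to\mathcal P(\omega)$ representing $\Phi$ and $\Phi^{-1}$. In the extension by $\mathbb B$, define
$$[\tau_u]_I\longmapsto[\tau_{\varphi\circ u}].$$
By (9),
$$\|\tau_u+\tau_v\in I\|=\|\tau_{\varphi\circ u}=^*\tau_{\varphi\circ v}\|,$$
so this map is well defined and injective. It preserves the Boolean operations, again by (9). It is onto, because $\tau_{\varphi\circ\psi\circ v}=^*\tau_v$ is forced for every $v$. Taking $u$ constant shows that it extends $\Phi$. By Theorem C, $\Phi$ is trivial. ∎

### Proof of Theorem A

Let $\lambda=\mathfrak d^+$ if $\kappa>\mathfrak d$, and let $\lambda=\aleph_1$ otherwise. Then $\lambda\le\kappa$, and by Lemma 3.2 it is forced that $\lambda$ is good.

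Use the index set $K=\kappa\times\omega$, and write the generic as $G=(G_\alpha)_{\alpha<\kappa}$ with $G_\alpha\in2^\omega$. Let $\dot I$ and $\dot\Phi$ be names that are forced to be a Borel ideal and an isomorphism $\mathcal P(\omega)/\dot I\to\mathcal P(\omega)/\mathrm{Fin}$. It suffices to show that $\dot\Phi$ is forced to be trivial, since a counterexample below a condition can be mixed with $\mathrm{Fin}$ and the identity off that condition.

A name for a Borel code of $\dot I$ depends on only countably many of the $G_\alpha$. Fix $\Lambda\subseteq\kappa$ of size $\lambda$ that avoids these indices. For $\alpha\in\Lambda$, put
$$U_\alpha=V[(G_\beta)_{\beta\ne\alpha}].$$
For $c\in2^\omega\cap U_\alpha$, let $G(\alpha,c)$ be obtained from $G$ by replacing $G_\alpha$ with $G_\alpha+c$. By (F2), and (F3) applied over $U_\alpha$, the point $G(\alpha,c)$ is generic over $V$ and generates the same extension as $G$. It also gives the same value to $\dot I$.

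Let $p_\alpha$ be the Boolean value of the statement
$$\text{there is }c\in2^\omega\cap U_\alpha\text{ with }\dot\Phi^{G(\alpha,c)}\ne\dot\Phi^G.$$

**Claim.** *There is $\alpha\in\Lambda$ with $p_\alpha=0$.*

Suppose not. Then some condition forces that $p_\alpha$ is in the generic filter for $\lambda$ many $\alpha$. Otherwise, by the ccc and the regularity of $\lambda$, the set of such $\alpha$ would be forced to lie in a fixed ground model set of size less than $\lambda$, and $p_\alpha$ would be $0$ outside that set.

Take a generic $G$ below such a condition, and work in $V[G]$. For $\lambda$ many $\alpha$, we can choose $c_\alpha\in2^\omega\cap U_\alpha$ such that
$$\Theta_\alpha=\dot\Phi^{G(\alpha,c_\alpha)}\circ(\dot\Phi^G)^{-1}$$
is an automorphism of $\mathcal P(\omega)/\mathrm{Fin}$ other than the identity. By Corollary 2.4, some $b\subseteq\omega$ is moved by $\Theta_\alpha$ for uncountably many $\alpha$.

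Choose a name $\dot b\in V$ for a subset of $\omega$ with $\dot b^G=b$. Choose a name $\dot a\in V$ such that $\dot\Phi[\dot a]_{\dot I}=[\dot b]$ is forced, and put $a=\dot a^G$ and $I=\dot I^G$. By (F1), the values of $\dot a$ and $\dot b$ depend on only countably many of the $G_\alpha$. For every other $\alpha$, these names have the same values under $G(\alpha,c_\alpha)$ as under $G$, so
$$\dot\Phi^{G(\alpha,c_\alpha)}[a]_I=[b]=\dot\Phi^G[a]_I.$$
Thus $\Theta_\alpha$ fixes $b$ for all but countably many $\alpha$. This contradiction proves the claim.

Fix $\alpha\in\Lambda$ with $p_\alpha=0$, and let $G$ be any generic. The ideal $\dot I^G$ is coded in $U_\alpha$. By (F2), $\dot\Phi$ determines a $\mathbb B_\omega$-name $\dot\Psi\in U_\alpha$. Its value at a real $t$ random over $U_\alpha$ is the value of $\dot\Phi$ at the generic obtained from $G$ by replacing $G_\alpha$ with $t$.

Since $p_\alpha=0$, the name $\dot\Psi$ is invariant over $U_\alpha$. Proposition 4.1, applied with ground model $U_\alpha$, shows that $\dot\Phi^G=\dot\Psi^{G_\alpha}$ is trivial. ∎

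## 6. Concluding remarks

1. Under (R), a Borel ideal $I$ satisfies $\mathcal P(\omega)/I\cong\mathcal P(\omega)/\mathrm{Fin}$ only if $I=\{a:a\cap X\text{ is finite}\}$ for some infinite $X$. Under CH, every $F_\sigma$ ideal has such a quotient (Just–Krawczyk [14]).

2. Starting from GCH, Theorem A makes (R) consistent with $\mathfrak c=\kappa$ for every $\kappa\ge\aleph_2$ of uncountable cofinality, together with $\mathfrak d=\aleph_1$. By [11], all the models of Theorems A and B contain destructible gaps.

3. For $\kappa\ge\aleph_2$, the only ground models not covered by Theorem A are those with $\mathfrak b=\aleph_1$ and $\kappa\le\mathfrak d$. We do not know whether $\aleph_2$ random reals suffice over every ground model.
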